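\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Twisted cusp forms and limit multiplicities]{Generic twisted cusp forms and the failure of limit multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

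\begin{abstract}
For every non-uniform lattice in $\mathrm{PSL}_2(\RR)$, including the modular group, we construct a tower of normal subgroups with trivial intersection along which Maass cusp forms have density zero. The limit multiplicity formula, which holds for towers of uniform lattices and for principal congruence subgroups, is thus false for general towers of arithmetic groups. We deduce this from a solution of the Phillips--Sarnak problem for regular character deformations: on any finite-area hyperbolic surface with cusps and of positive genus, almost every unitary character of the compactified surface carries no cusp form at all. No assumption on multiplicities or on $L$-values is made. The proof shows that, among all complex characters, those carrying a cusp form with a given eigenvalue have complex codimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limit multiplicities of cusp forms}
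Let $\Gamma\subset\mathrm{PSL}_2(\RR)$ be a lattice, and let $\Delta$ be the non-negative Laplacian of the hyperbolic plane $\HH$. We write $N(\Gamma,\Lambda)$ for the number of Maass cusp forms on $\Gamma\backslash\HH$ with eigenvalue at most $\Lambda$, counted with multiplicity. A \emph{tower} in $\Gamma$ is a decreasing sequence of normal subgroups $\Gamma_n$ of finite index with trivial intersection. Along a tower the surfaces $\Gamma_n\backslash\HH$ converge to $\HH$. The \emph{limit multiplicity formula} predicts that their discrete spectra converge to the Plancherel measure:
\begin{equation}\label{eq:LM}
\lim_{n\to\infty}\frac{N(\Gamma_n,\Lambda)}{\Area(\Gamma_n\backslash\HH)}=\frac1{2\pi}\int_0^{\sqrt{\Lambda-1/4}}r\tanh(\pi r)\,dr,\qquad \Lambda>\tfrac14 .
\end{equation}
Our first result is that \eqref{eq:LM} can fail completely as soon as there is a cusp.

\begin{thm}\label{thm:tower}
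Let $\Gamma$ be any non-uniform lattice in $\mathrm{PSL}_2(\RR)$, for instance $\mathrm{PSL}_2(\ZZ)$.
\begin{enumerate}
\item There is a tower $(\Gamma_n)$ in $\Gamma$ such that
\[
\lim_{n\to\infty}\frac{N(\Gamma_n,\Lambda)}{\Area(\Gamma_n\backslash\HH)}=0\qquad\text{for every }\Lambda>0 .
\]
\item Let $f:\mathbb N\to(0,\infty)$ tend to infinity, however slowly. There is a decreasing sequence of subgroups $\Gamma_n$ of finite index, with $\Gamma_n$ contained in every subgroup of $\Gamma$ of index at most $n$, such that
\[
N(\Gamma_n,n)\le f([\Gamma:\Gamma_n])\qquad\text{for every }n .
\]
\end{enumerate}
\end{thm}

The limit multiplicity problem goes back to DeGeorge and Wallach \cite{DW}. For uniform lattices, where every eigenfunction is counted, \eqref{eq:LM} holds along all towers by \cite{DW} and Delorme \cite{De}. See \cite{7s} for more general sequences. For non-uniform lattices one must also show that the continuous spectrum is negligible. This is known for principal congruence subgroups of $\mathrm{PSL}_2(\ZZ)$, see Deitmar--Hoffmann \cite{DH} and Finis--Lapid--M\"uller \cite{FLM}, where the arithmetic form of the scattering matrix is used.

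A family of non-congruence subgroups, the Fermat groups, was studied by Phillips and Sarnak \cite{PS91}. These all contain the commutator subgroup of $\Gamma(2)$, so the corresponding surfaces do not converge to $\HH$. We know of no earlier tower for which \eqref{eq:LM} was shown to fail.

\subsection{Twisted cusp forms}
Theorem \ref{thm:tower} comes from a statement about characters. From now on $\Gamma$ is non-uniform. Let $X$ be the compact Riemann surface obtained by adding the cusps to $\Gamma\backslash\HH$, and let $G$ be its genus. A character $\chi:\Gamma\to\CC^*$ is \emph{regular} if it is trivial on all parabolic and elliptic elements, that is, if it factors through $\pi_1(X)$. Regular characters form a group $(\CC^*)^{2G}$, and the unitary ones form a compact torus $\TT$ of dimension $2G$.

For $\chi\in\TT$, let $N(\Gamma,\chi,\Lambda)$ count the cusp forms with character $\chi$ and eigenvalue at most $\Lambda$, see \S\ref{sec:cusp}. Every $L^2$ eigenfunction with eigenvalue in the continuous spectrum $[\frac14,\infty)$ is a cusp form.

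\begin{thm}\label{thm:unitary}
Let $\Gamma$ be a non-uniform lattice of genus $G\ge1$ and let $\Lambda>0$. The set $\cU_\Lambda=\{\chi\in\TT\mid N(\Gamma,\chi,\Lambda)=0\}$ has the following properties:
\begin{itemize}
\item it is open;
\item its complement is locally contained in the zero set of a non-zero real-analytic function;
\item its complement contains $O_{\Gamma,\Lambda}(m^{2G-1})$ of the $m^{2G}$ characters with $\chi^m=1$.
\end{itemize}
In particular, for $\chi$ in a dense $G_\delta$ subset of $\TT$ of full measure, there is no cusp form with character $\chi$, and the twisted Laplacian has no embedded eigenvalue.
\end{thm}

Phillips and Sarnak \cite{PS85} discovered that cusp forms are unstable, and conjectured that a generic deformation destroys them, see \cite{Sa03}. There are two natural finite-dimensional deformations: one can move $\Gamma$ in Teichm\"uller space, or one can move the character. For regular characters, Sarnak \cite{Sa90} found a sufficient condition for a given form to dissolve, namely the non-vanishing of a Rankin--Selberg $L$-value. Petridis and Risager \cite{PR} gave necessary and sufficient conditions of higher order. These conditions have to be checked one form at a time.

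The global results of Wolpert \cite{Wo} and Luo \cite{Lu} in Teichm\"uller space assume bounds on multiplicities. So do those of Phillips and Sarnak \cite{PS94} for characters that close a cusp; see also Balslev--Venkov \cite{BV}. Unconditional absence of cusp forms was proved by Colin de Verdi\`ere \cite{CdV} for generic metrics of variable curvature, and by Hillairet and Judge \cite{HJ} for the Neumann problem on generic hyperbolic triangles with a cusp.

Theorem \ref{thm:unitary} settles the problem for regular characters, for every $\Gamma$ that has a non-trivial one. The surface is fixed and may be arithmetic, and all its cusps stay open. When there is one cusp and no torsion, as for the commutator subgroup of $\mathrm{PSL}_2(\ZZ)$, every character is regular. The theorem says nothing about deformations of $\Gamma$ itself.

For the one-parameter families $\chi_{t\theta}$ considered in \cite{Sa90,PR} (see \S\ref{sec:char} for the notation), we obtain the following.

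\begin{cor}\label{cor:lines}
Let $G\ge1$. For almost every $\theta\in iH^1(X,\RR)$ and every $\Lambda$, the set of $t\in\RR$ with $N(\Gamma,\chi_{t\theta},\Lambda)\neq0$ is discrete. Thus every cusp form dissolves in the direction $\theta$.
\end{cor}

\subsubsection{Non-unitary characters}
The definition of a cusp form makes sense for any regular character and any complex eigenvalue. The following is the core of the paper.

\begin{thm}\label{thm:complex}
Let $\Gamma$ be a non-uniform lattice of genus $G\ge1$ and let $\lambda\in\CC$. The regular characters that carry a cusp form with eigenvalue $\lambda$ form a closed analytic subset of $(\CC^*)^{2G}$ of complex codimension at least two.
\end{thm}

The strategy is borrowed from Humbert and Tao \cite{HT}, who used it for twisted Pollicott--Ruelle resonances. One lets the twist be non-unitary, reduces the spectral condition to a holomorphic condition on finite matrices, and then uses analytic continuation on the representation variety to move to a region where the condition can be decided. In \cite{HT} that region is the unitary locus, and the conclusion concerns non-unitary twists. Here the roles are reversed: we decide the question at infinity in $(\CC^*)^{2G}$ and draw conclusions on $\TT$.

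Other ingredients also have precedents. Analytic families of cusp forms are treated through the truncation of Lax and Phillips \cite{LP}, as in \cite{CdV,PS85,HJ}. Large complex characters of $\ZZ^d$ are a classical tool in Floquet theory, see Thomas \cite{Th} and Kn\"orrer--Trubowitz \cite{KT}. Holomorphic Morse phases on surfaces were used in inverse problems by Bukhgeim \cite{Bu} and Guillarmou--Tzou \cite{GT}.

\subsubsection{Size of the exceptional set}
Codimension one in Theorem \ref{thm:unitary} cannot be improved in general. Suppose that $G=1$, that there is one cusp, and that $\Gamma\backslash\HH$ has an orientation-reversing isometric involution. The involution preserves a line in $iH^1(X,\RR)$ pointwise. For $\theta$ on this line it commutes with the twisted Laplacian, and odd functions have zero constant term. Hence the whole circle of characters $\chi_\theta$ carries infinitely many cusp forms.

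\subsection{Further questions}
Our bounds are not uniform in $\Lambda$, and we do not know the answers to the following questions.

\begin{quest}
Is there a regular character of finite order of a subgroup of finite index of $\mathrm{PSL}_2(\ZZ)$ that carries only finitely many cusp forms?
\end{quest}

\begin{quest}
Do cusp forms have density zero on a uniformly random cover of large degree of a fixed surface with cusps?
\end{quest}

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we fix notation and state the classical results that we use. In \S\ref{sec:pert} we show that the existence of a cusp form is an analytic condition on the character and the eigenvalue. Theorem \ref{thm:complex} is then obtained in three steps.
\begin{itemize}
\item In \S\ref{sec:large} we send the character to infinity in the direction of a holomorphic form $\omega$. Cusp forms then converge to holomorphic sections of a line bundle on a nodal curve. This curve consists of $X$ and its conjugate, glued at the zeros of $\omega$ and at one cusp.
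\item In \S\ref{sec:nodal} we show that, for a suitable $\omega$, such sections exist only in codimension two.
\item In \S\ref{sec:proofs} we show that a hypersurface of characters must reach infinity in the direction of $\omega$, and that it cannot converge to a set of codimension two.
\end{itemize}
Theorem \ref{thm:unitary} and Corollary \ref{cor:lines} are also proved in \S\ref{sec:proofs}, and Theorem \ref{thm:tower} in \S\ref{sec:towers}.

\section{Preliminaries}\label{sec:prelim}
Until the end of \S\ref{sec:proofs} we assume that $G\ge1$.

\subsection{Regular characters}\label{sec:char}
Let $P\subset X$ be the set of cusps and $E\subset X$ the set of elliptic points. Let $\Omega$ be the space of holomorphic $1$-forms on $X$, and let $\cH=\Omega\oplus\overline\Omega\cong H^1(X,\CC)$ be the space of harmonic forms. The forms with periods in $2\pi i\ZZ$ form a lattice $\cL$ in the real subspace $\cH_u=iH^1(X,\RR)$. Pulling $\theta\in\cH$ back to $\HH$, we set
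\[
\chi_\theta(\gamma)=\exp\int_z^{\gamma z}\theta .
\]
This identifies $\cH/\cL$ with the group of regular characters, and $\cH_u/\cL$ with $\TT$.

\subsection{Cusp forms}\label{sec:cusp}
At each cusp we use a coordinate $z=x+iy$ on $\HH$ in which the stabilizer is generated by $z\mapsto z+1$. Let $\chi$ be regular and $\lambda\in\CC$. A \emph{cusp form} for $(\chi,\lambda)$ is a non-zero smooth function $U$ on $\HH$ such that
\[
\Delta U=\lambda U,\qquad U(\gamma z)=\chi(\gamma)U(z)\quad(\gamma\in\Gamma),
\]
and such that, at each cusp, $U$ is square integrable on $\{0\le x\le1,\ y\ge1\}$ for the hyperbolic area and $\int_0^1U(x+iy)\,dx=0$. We define
\begin{gather*}
Z=\{(\theta,\lambda)\in\cH\times\CC\mid\text{there is a cusp form for }(\chi_\theta,\lambda)\},\\
Z_\lambda=\{\theta\in\cH\mid(\theta,\lambda)\in Z\}.
\end{gather*}

Let $w$ be a holomorphic coordinate on $X$, and write the hyperbolic area form as $\mu=V\,dA$, where $dA$ is Lebesgue measure. The eigenvalue equation reads
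\begin{equation}\label{eq:eigen}
\partial_{\bar w}\partial_wU=-\tfrac\lambda4VU .
\end{equation}
If $w$ is centered at a cusp, then $V=O(|w|^{-2}(\log|w|)^{-2})$. If it is centered at an elliptic point of order $m$, then $V=O(|w|^{2/m-2})$. Since $\chi$ is regular, $U$ is a single-valued function of $w$ in both cases.

\begin{lem}\label{lem:local}
Near a cusp, a cusp form extends to a Lipschitz function of $w$ that vanishes at $w=0$. Near an elliptic point of order $m$, it is continuous and $|dU|=O(|w|^{1/m-1})$.
\end{lem}

\begin{proof}
The second claim holds because $U$ is smooth in the variable $w^{1/m}$. At a cusp, write $U=\sum_{n\ne0}c_n(y)e^{2\pi inx}$ and $\lambda=\frac14-\nu^2$. Square integrability forces $c_n(y)$ to be a multiple of $k(2\pi|n|y)$, where $k(t)=\sqrt t\,K_\nu(t)$. Both $k(t)$ and $-k'(t)$ are asymptotic to $\sqrt{\pi/2}\,e^{-t}$. Hence, for $y_1$ large and $y\ge y_1$,
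\[
|c_n(y)|+|n|^{-1}|c_n'(y)|\le C|c_n(y_1)|\,e^{-2\pi|n|(y-y_1)} .
\]
Summing over $n$ gives $|U|+|\nabla_{x,y}U|=O(e^{-2\pi y})$. This is the first claim, in the coordinate $w=e^{2\pi iz}$.
\end{proof}

\subsection{A nodal curve}\label{sec:curve}
Fix a cusp $p\in P$. Call $\omega\in\Omega\setminus\{0\}$ \emph{admissible} if its zeros are simple and lie outside $P\cup E$. Let $Q$ be the set of its $2G-2$ zeros and put $S=Q\cup\{p\}$. Let $X'$ be $X$ with the conjugate complex structure. We denote by $C_\omega$ the projective nodal curve obtained by gluing $X$ to $X'$ at each point of $S$. It does not change when $\omega$ is multiplied by a non-zero constant.

A line bundle on $C_\omega$ consists of line bundles $L_1$ on $X$ and $L_2$ on $X'$, together with isomorphisms $c_x:L_{2,x}\to L_{1,x}$ for $x\in S$. Its sections are the pairs $(\eta_1,\eta_2)$ of holomorphic sections with $\eta_1(x)=c_x\eta_2(x)$ on $S$. The bundles of bidegree $(0,0)$ form a semiabelian variety $J$, and there is an exact sequence
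\[
1\to T\to J\xrightarrow{\ \pi\ }A\to0,\qquad T=(\CC^*)^S/\CC^*,\quad A=\Pic^0(X)\times\Pic^0(X').
\]
The torus $T$ acts by rescaling the $c_x$. Its characters are the divisors $n\in\ZZ^S$ of degree zero.

Pushing the sequence out along $n$ gives an extension $J_n$ of $A$ by $\CC^*$. The fiber of $J_n$ over $(L_1,L_2)$ is the line $\bigotimes_x(L_{1,x}\otimes L_{2,x}^{-1})^{n(x)}$ with its origin removed. Therefore, under the identifications $\mathrm{Ext}(A,\CC^*)=\widehat A\cong A$, the class of $J_n$ is, up to sign,
\begin{equation}\label{eq:an}
a(n)=\big(\mathcal O_X(n),\mathcal O_{X'}(-n)\big).
\end{equation}
See \cite{OS} and \cite[Chapter VII]{Se} for these facts.

For $\theta\in\cH$, let $\Phi(\theta)\in J$ be the pullback of the flat bundle $(X\times\CC,d+\theta)$ under the folding map $C_\omega\to X$. Explicitly, it is the trivial bundle with the operator $\bar\partial+\theta^{0,1}$ on $X$ and $\partial+\theta^{1,0}$ on $X'$, glued by $c_x=1$. The map $\Phi:\cH\to J$ is a holomorphic homomorphism, and $\pi\circ\Phi$ is a local isomorphism by the Hodge decomposition. We thus view $\cH$ as a subspace of $\Lie J$, with $\Phi=\exp|_{\cH}$.

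\subsection{Classical theorems}\label{sec:classical}
Besides basic facts on analytic sets \cite{Ch}, we use the following four results.

\smallskip
\noindent\emph{Bochner's tube theorem} \cite[Theorem 2.5.10]{Ho}. If $O\subset\RR^d$ is open and connected, every holomorphic function on $O+i\RR^d$ extends holomorphically to $\mathrm{conv}(O)+i\RR^d$.

\smallskip
\noindent\emph{The Ax--Schanuel theorem} \cite{Ax,Ki}. Let $B$ be a complex semiabelian variety and $Y\subset\Lie B$ a connected complex submanifold. Suppose that $\exp Y$ lies in no translate of a proper algebraic subgroup. Then the Zariski closure of $\{(y,\exp y)\mid y\in Y\}$ in $\Lie B\times B$ has dimension at least $\dim B+\dim Y$.

\smallskip
\noindent\emph{Rosenlicht's theorem} \cite{Ro}. A nowhere vanishing regular function on a connected algebraic group is a constant multiple of a character.

\smallskip
\noindent\emph{The general position theorem} \cite[Chapter III, \S1]{ACGH}. If $G\ge3$ and $X$ is not hyperelliptic, then any $G-1$ of the zeros of a general $\omega\in\Omega$ impose independent linear conditions on $\Omega$.

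\section{Perturbation theory}\label{sec:pert}

\begin{prop}\label{prop:analytic}
The set $Z$ is a closed analytic subset of $\cH\times\CC$, and it meets each line $\{\theta\}\times\CC$ in a discrete set. For each $\Lambda$, the number $N(\Gamma,\chi,\Lambda)$ is bounded uniformly in $\chi\in\TT$.
\end{prop}

\begin{proof}
Choose a linear map $\theta\mapsto\theta^c$, compatible with complex conjugation, such that $\theta^c$ is a smooth closed form cohomologous to $\theta$ that vanishes near $E$ and on disjoint cusp neighborhoods $\{y>y_0\}$. Functions with character $\chi_\theta$ can be written $U=v\exp\int\theta^c$, where $v$ is a function on $\Gamma\backslash\HH$.

Let $H^1$ be the Sobolev space of $\Gamma\backslash\HH$. Let $\mathcal V\subset H^1$ consist of the functions whose constant terms vanish for $y>y_0$. The inclusion $\mathcal V\subset L^2$ is compact \cite[Lemma 8.7]{LP}. Define $\mathbf T(\theta,\lambda):\mathcal V\to(H^1)'$ by the bilinear form
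\[
\langle\mathbf T(\theta,\lambda)v,\varphi\rangle=\int(dv+\theta^cv)\wedge*(d\varphi-\theta^c\varphi)-\lambda\int v\varphi\,\mu .
\]
If $v$ is in the kernel, then $U$ is a smooth eigenfunction. Its constant terms solve a second order ordinary differential equation and vanish for $y>y_0$, so they vanish identically. Conversely, a cusp form gives an element of the kernel by Lemma \ref{lem:local}. Thus $Z$ is the set where $\mathbf T$ is not injective.

The family $\mathbf T$ is polynomial in $(\theta,\lambda)$, and $\mathbf T(0,-1)$ is an isometric embedding. The difference $\mathbf T(\theta,\lambda)-\mathbf T(0,-1)$ is compact, because $\theta^c$ has compact support and $\mathcal V\subset L^2$ is compact. Hence each $\mathbf T(\theta,\lambda)$ has finite-dimensional kernel and closed range.

Let $K$ and $R$ be the kernel and the range at a given point. Near that point, write
\[
\mathbf T=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix}:K^\perp\oplus K\to R\oplus R^\perp .
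\]
The block $T_{11}$ is invertible. So $\mathbf T$ fails to be injective exactly when the holomorphic family $T_{22}-T_{21}T_{11}^{-1}T_{12}:K\to R^\perp$ does. This means that all its minors of size $\dim K$ vanish, and so $Z$ is closed and analytic.

For fixed $\theta$ and very negative real $\lambda$, we have $\Re\langle\mathbf Tv,\bar v\rangle>0$ for $v\ne0$. Thus $Z\cap(\{\theta\}\times\CC)$ is a proper analytic subset of a line, hence discrete.

Finally, let $\theta$ lie in a bounded fundamental domain of $\cH_u/\cL$. On the span of the cusp forms with eigenvalue at most $\Lambda$ we have $\|dv+\theta^cv\|^2\le\Lambda\|v\|^2$. Hence $\|dv\|^2\le(2\Lambda+C)\|v\|^2$ there, with $C$ independent of $\theta$. Since $\mathcal V\subset L^2$ is compact, this bounds the dimension of the span.
\end{proof}

\section{Cusp forms for large characters}\label{sec:large}

\begin{prop}\label{prop:limit}
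Let $\omega$ be admissible. Let $\alpha_j\in\Omega$ and $\tau_j\to+\infty$ satisfy
\[
\alpha_j/\tau_j\to\omega,\qquad\alpha_j-\bar\alpha_j\in\cL .
\]
After passing to a subsequence, there is a line bundle $M$ on $C_\omega$ of bidegree $(2G-2,2G-2)$ with the following property. If $\lambda\in\CC$, and if $\theta_j\to\theta$ and $\theta_j+\alpha_j+\bar\alpha_j\in Z_\lambda$ along some further subsequence, then
\[
H^0(C_\omega,M\otimes\Phi(\theta))\neq0 .
\]
\end{prop}

\begin{proof}
We first set up charts and define $M$. We then normalize the cusp forms and pass to the limit in three steps.

\smallskip
\emph{Charts.} Each point of $X$ is the center of a coordinate $w$ in which $2\omega=-d(w^k)$, where $k=2$ on $Q$ and $k=1$ elsewhere. Fix finitely many such charts $\{|w|<5\delta\}$, with $\delta$ depending on the chart and $5\delta<e^{-2}$, such that:
\begin{itemize}
\item the discs $\{|w|<\delta\}$ cover $X$;
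\item every point of $Q\cup P\cup E$ is a center;
\item no chart contains a point of $P\cup E$ other than its center.
\end{itemize}
For large $j$, each chart can be perturbed to a chart $\{|w|<4\delta\}$ in which
\[
2\alpha_j=-\tau_j\,d(w^k).
\]
The center is unchanged if $k=1$, and is the nearby zero of $\alpha_j$ if $k=2$. The perturbed charts converge to the original ones, and their discs $\{|w|<\delta\}$ still cover $X$. We work in the perturbed charts. Constants $C$ are independent of $j$.

Since $\alpha_j-\bar\alpha_j\in\cL$, the function $\kappa_j=\exp\int_p(\alpha_j-\bar\alpha_j)$ is single-valued on $X$ and has modulus one. In each chart, let $\varepsilon_j$ be its value at the center. We pass to a subsequence along which all the $\varepsilon_j$ converge.

For $x\in S$, let $\varepsilon_x$ be the limit in the chart at $x$, and let $v_x\in T_xX$ be the real vector $\partial/\partial\Re w$ of the limiting chart. We define $M$ by gluing the bundle of $(1,0)$-forms on $X$ to the bundle of $(0,1)$-forms on $X$, which is the canonical bundle of $X'$, through the relations
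\begin{equation}\label{eq:glue}
\varepsilon_x\,\eta_1(v_x)+\bar\varepsilon_x\,\eta_2(v_x)=0,\qquad x\in S .
\end{equation}
The bundle $M$ does not depend on $\lambda$ or on $(\theta_j)$.

\smallskip
\emph{Normalization.} Let $\vartheta_j=\theta_j+\alpha_j+\bar\alpha_j$, and let $u_j\exp\int\vartheta_j$ be a cusp form with eigenvalue $\lambda$. By Lemma \ref{lem:local}, $u_j$ is a continuous function on $X$ that vanishes on $P$. Put
\[
\eta_{1,j}=\kappa_j^{-1}(du_j+\vartheta_ju_j)^{1,0},\qquad\eta_{2,j}=\kappa_j\,(du_j+\vartheta_ju_j)^{0,1}.
\]
Fix a smooth metric on $X$, and fix $\beta\in(0,1)$ larger than $1-1/m$ for the order $m$ of every elliptic point. Set $\varpi=1+\sum_{x\in E}\mathrm{dist}(\cdot,x)^{-\beta}$. A cusp form is not constant, so by Lemma \ref{lem:local} we may rescale $u_j$ to have
\begin{equation}\label{eq:norm}
\sup_{X\setminus(P\cup E)}\varpi^{-1}\big(|\eta_{1,j}|+|\eta_{2,j}|\big)=1 .
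\end{equation}

We now drop the index $j$. In a chart, let $\Theta$ be the primitive of $\theta_j$ that vanishes at the center. It converges as $j\to\infty$. Up to a constant factor, the cusp form is
\[
U=e^{\Theta}e^{-\tau\Re w^k}u .
\]
Write $e^\Theta\eta_1=f_1\,dw$ and $e^\Theta\eta_2=f_2\,d\bar w$. Since $\kappa=\varepsilon\,e^{-i\tau\operatorname{Im}w^k}$, we have
\begin{equation}\label{eq:dU}
dU=\varepsilon\,e^{-\tau w^k}f_1\,dw+\bar\varepsilon\,e^{-\tau\bar w^k}f_2\,d\bar w,\qquad|f_1|+|f_2|\le C\varpi .
\end{equation}
Substituting this in \eqref{eq:eigen} gives, away from $P\cup E$,
\begin{equation}\label{eq:dbar}
|\partial_{\bar w}f_1|=|\partial_wf_2|=\tfrac{|\lambda|}4V|e^\Theta u|\le CV|u| .
\end{equation}

\smallskip
\emph{Step 1: $u$ tends to zero.} Let $|w_0|\le2\delta$ and put $w(t)=w_0+st$ for $0\le t\le\delta$. Here $s=1$ if $k=1$, while for $k=2$ we choose $s=\pm1$ with $s\Re w_0\ge0$. In both cases $\Re w(t)^k-\Re w_0^k\ge t^k$. Integrating \eqref{eq:dU} along this segment gives
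\begin{equation}\label{eq:descent}
|u(w_0)|\le Ce^{-\tau\delta^k}\sup_X|u|+C\int_0^\delta e^{-\tau t^k}\varpi(w(t))\,dt .
\end{equation}
If the center is not elliptic, the integral is $O(\tau^{-1/k})$. If it is elliptic, then $k=1$ and $\varpi(w(t))\le C|t+\Re w_0|^{-\beta}$, so the integral is $O(\tau^{\beta-1})$. Taking the supremum over all charts and absorbing the first term, we get $\sup_X|u|\to0$.

In a chart centered at a cusp, \eqref{eq:descent} now gives $|u|\le C/\tau$. For $|w|\le1/\tau$ we can also integrate \eqref{eq:dU} from the center, where $U=0$, and obtain $|u|\le C|w|$. Thus, in such a chart,
\begin{equation}\label{eq:ucusp}
|u(w)|\le C\min(|w|,1/\tau),\qquad|w|\le2\delta .
\end{equation}

\smallskip
\emph{Step 2: the forms $\eta_1,\eta_2$ converge.} For $|w|<2\delta$, let
\[
I(w)=\int_{|w'|<2\delta}\frac{V(w')\,|u(w')|}{|w-w'|}\,dA(w').
\]
We claim that $\sup I/\varpi\to0$. If the center is not in $P\cup E$, then $V$ is bounded and Step 1 suffices. At an elliptic point we have $V\le C|w|^{-1-\beta}$, so $I(w)\le C|w|^{-\beta}\sup|u|$.

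At a cusp, \eqref{eq:ucusp} gives $V|u|\le Cb_\tau(|w|)$, where
\[
b_\tau(r)=\frac{\min(r,1/\tau)}{r^2\log^2r}.
\]
This function is decreasing on $(0,e^{-2})$. Treating the regions $|w'|\le|w-w'|$ and $|w'|>|w-w'|$ separately, we find
\[
I(w)\le C\int_0^{2\delta}b_\tau(r)\,dr .
\]
The right side tends to zero by dominated convergence, since $b_\tau(r)\le(r\log^2r)^{-1}$. This proves the claim.

Let $g_1$ be the Cauchy transform of $\partial_{\bar w}f_1$ over $\{|w|<2\delta\}$. By \eqref{eq:dbar}, $\sup|g_1|/\varpi\to0$. The function $f_1-g_1$ is holomorphic away from the center and is $O(|w|^{-\beta})$ with $\beta<1$, so it is holomorphic in the whole disc. By the maximum principle it is bounded on $\{|w|\le\frac32\delta\}$, uniformly in $j$. The same argument applies to $\overline{f_2}$.

By Montel's theorem, along a subsequence, $\eta_{1,j}$ and $\eta_{2,j}$ converge in the weighted norm of \eqref{eq:norm} to smooth forms $\eta_1^\infty$ and $\eta_2^\infty$ on $X$. By \eqref{eq:norm}, these are not both zero. Locally, $\eta_1^\infty\exp\int\theta$ is holomorphic and $\eta_2^\infty\exp\int\theta$ is antiholomorphic. They are therefore holomorphic sections of the restrictions of $M\otimes\Phi(\theta)$ to $X$ and to $X'$.

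\smallskip
\emph{Step 3: the gluing relations.} In the chart at a point $x\in S$, the weight $\varpi$ is bounded. So $f_1$ and $f_2$ converge uniformly to continuous functions, whose values at $0$ are $\eta_1^\infty(v_x)$ and $\eta_2^\infty(v_x)$.

For $x\in Q$, we integrate \eqref{eq:dU} over the real segment $[-\delta,\delta]$:
\[
\int_{-\delta}^\delta e^{-\tau t^2}\big(\varepsilon f_1(t)+\bar\varepsilon f_2(t)\big)dt=U(\delta)-U(-\delta)=O(e^{-\tau\delta^2}).
\]
Multiplying by $\sqrt\tau$ and letting $j\to\infty$ gives \eqref{eq:glue} at $x$. For $x=p$, we integrate over $[0,\delta]$ and use $U(0)=0$:
\[
\int_0^\delta e^{-\tau t}\big(\varepsilon f_1(t)+\bar\varepsilon f_2(t)\big)dt=U(\delta)=O(e^{-\tau\delta}).
\]
Multiplying by $\tau$ gives \eqref{eq:glue} at $p$. Thus $(\eta_1^\infty,\eta_2^\infty)$ is a non-zero section of $M\otimes\Phi(\theta)$.
\end{proof}

\section{Sections on the nodal curve}\label{sec:nodal}
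We have no control over the phases $\varepsilon_x$ in \eqref{eq:glue}. We therefore need a statement that holds for every $M$.

\begin{prop}\label{prop:codim}
There is an admissible $\omega$ such that, for every line bundle $M$ on $C_\omega$ of bidegree $(2G-2,2G-2)$, the analytic set
\[
\{\theta\in\cH\mid H^0(C_\omega,M\otimes\Phi(\theta))\ne0\}
\]
has complex codimension at least two.
\end{prop}

Let $W=\{L\in J\mid H^0(C_\omega,M\otimes L)\ne0\}$. It is Zariski closed by semicontinuity, and the set in the proposition is $\Phi^{-1}(W)$.

Suppose first that $G=1$, so that $S=\{p\}$ and $J=A$. A non-zero section of a bundle of degree zero has no zeros. The relation at $p$ then forces both components of a non-zero section to be non-zero. Hence $W$ is a single point, and $\Phi^{-1}(W)$ is discrete in $\cH\cong\CC^2$.

In the rest of this section $G\ge2$. We will label $Q=\{q_1,q_1',\dots,q_{G-1},q_{G-1}'\}$ and use the embedding $\sigma:\CC^*\to T$ for which $\sigma(t)$ has entries $t$ at each $q_i$, $t^{-1}$ at each $q_i'$, and $1$ at $p$.

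\begin{lem}\label{lem:omega}
One can choose an admissible $\omega$ and a labeling of $Q$ with the following property. If $n\in\ZZ^S$ has degree zero and $a(n)$ lies in an abelian subvariety of $A$ of dimension at most one, then $n(q_i)=n(q_i')$ for all $i$.
\end{lem}

\begin{proof}
We first find an admissible $\omega_0$ and a labeling of its zeros such that, for each $i$, there are $\omega_1,\omega_2\in\Omega$ whose product vanishes on $Q\setminus\{q_i,q_i'\}$ but not at $q_i$.

If $X$ is not hyperelliptic, take $\omega_0$ general and any labeling. Split $Q\setminus\{q_i,q_i'\}$ into two sets of $G-2$ points. By the general position theorem, each set is contained in the zeros of a form that does not vanish at $q_i$. If $X$ is hyperelliptic, the holomorphic forms are the pullbacks of the sections of $\mathcal O_{\mathbb P^1}(G-1)$. Let $q_i'$ be the conjugate of $q_i$, and let $\omega_1=\omega_2$ vanish on the other $G-2$ pairs but not at $q_i$.

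In both cases $\omega_1\omega_2/\omega_0$ has poles only at $q_i$ and $q_i'$, and its residues there are opposite and non-zero.

Now let $\omega$ vary in a small ball around $\omega_0$, and label its zeros by continuity. Fix $n$ with $n(q_i)\ne n(q_i')$ for some $i$. The map $\omega\mapsto\mathcal O_X(n)\in\Pic^0(X)$ is holomorphic. Its derivative at $\omega_0$ in the direction $\omega_1$ is the element $v\in\Omega^*$ given by
\[
v(\omega_2)=-\sum_{q\in Q}n(q)\Res_q\frac{\omega_1\omega_2}{\omega_0}.
\]
For the forms found above, $v(\omega_2)\neq0$. The second component of $a(n)$ in \eqref{eq:an} is, up to sign, the conjugate map, so it is antiholomorphic in $\omega$. The derivatives of $a(n)$ in the directions $\omega_1$ and $i\omega_1$ are thus $(v,v')$ and $(iv,-iv')$, with $v,v'\ne0$. They are linearly independent over $\CC$.

Hence, for each abelian subvariety $A'$ of dimension at most one, the condition $a(n)\in A'$ defines a proper real-analytic subset of the ball. There are countably many pairs $(n,A')$, and we choose $\omega$ outside all these subsets.
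\end{proof}

We fix this $\omega$ and this labeling.

\begin{lem}\label{lem:subgroup}
A connected algebraic subgroup $B\subset J$ with $\dim\pi(B)\ge2G-1$ contains $\sigma(\CC^*)$.
\end{lem}

\begin{proof}
Suppose not. Then some character $n$ of $T$ is trivial on $B\cap T$ and non-trivial on $\sigma(\CC^*)$, so $\sum_i(n(q_i)-n(q_i'))\ne0$. The homomorphism $B\to J_n$ factors through $B/(B\cap T)=\pi(B)$, so $J_n$ splits over $\pi(B)$. The class $\pm a(n)$ of $J_n$ thus lies in the kernel of $\widehat A\to\widehat{\pi(B)}$. This kernel is the abelian variety dual to $A/\pi(B)$, which has dimension at most one. This contradicts Lemma \ref{lem:omega}.
\end{proof}

\begin{lem}\label{lem:degenerate}
For each $M$ there is a closed subvariety $D\subset A$ of codimension at least two with the following property. If $L_k\to L$ in $J$, if $t_k\to0$ or $t_k\to\infty$, and if $\sigma(t_k)L_k\in W$ for all $k$, then $\pi(L)\in D$.
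\end{lem}

\begin{proof}
Suppose that $t_k\to0$. The other case is obtained by exchanging $q_i$ and $q_i'$. Let $M_1$ and $M_2$ be the restrictions of $M\otimes L$ to $X$ and $X'$.

Take non-zero sections of $M\otimes\sigma(t_k)L_k$, normalized in the supremum norm on $X\sqcup X'$. They solve Cauchy--Riemann equations with convergent coefficients. So a subsequence converges to a non-zero pair $(\eta_1,\eta_2)\in H^0(M_1)\times H^0(M_2)$. In the limit, the gluing relations become
\[
\eta_1(q_i)=0,\qquad\eta_2(q_i')=0,\qquad\eta_1(p)=c_p\,\eta_2(p).
\]
If $\eta_1$ and $\eta_2$ are both non-zero, then $M_1(-\sum q_i)$ and $M_2(-\sum q_i')$ are effective of degree $G-1$. This is a condition of codimension one on each factor of $A$. If $\eta_2=0$, then $M_1(-p-\sum q_i)$ is effective of degree $G-2$, which is a condition of codimension two on the first factor. The case $\eta_1=0$ is symmetric.
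\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:codim}]
Suppose that $\Phi^{-1}(W)$ contains a connected complex submanifold $Y$ of dimension $2G-1$. Tensoring $M$ with some $\Phi(\theta)$, we may assume that $0\in Y$.

Let $W_0\subset W$ be the Zariski closure of $\Phi(Y)$, which is irreducible. Let $B$ be the smallest algebraic subgroup of $J$ containing $W_0$. It is a semiabelian variety, and $Y\subset\cH\cap\Lie B$. Since $\pi\circ\Phi$ is a local isomorphism, $\dim\pi(B)\ge2G-1$. By Lemma \ref{lem:subgroup}, $B$ contains $\sigma(\CC^*)$.

The graph of $\exp$ over $Y$ lies in $(\cH\cap\Lie B)\times W_0$. The Ax--Schanuel theorem therefore gives
\[
\dim(\cH\cap\Lie B)+\dim W_0\ge\dim B+2G-1 .
\]
So either $W_0=B$, or $W_0$ is a hypersurface of $B$ and $\cH\subset\Lie B$. In the first case Lemma \ref{lem:degenerate} gives $\pi(B)\subset D$, which is impossible for reasons of dimension. We are thus in the second case, and $\pi(B)=A$.

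The map $B\to B'=B/\sigma(\CC^*)$ is a principal $\CC^*$-bundle. Complete it to a $\mathbb P^1$-bundle by adding the sections $0$ and $\infty$, and let $\overline W_0$ be the closure of $W_0$. This is a hypersurface in a smooth variety. If it meets one of the two sections, it does so in codimension one in that section. By Lemma \ref{lem:degenerate}, however, the intersection lies over $D$. The preimage of $D$ under the surjective homomorphism $B'\to A$ has codimension at least two. Hence $\overline W_0$ meets neither section.

It follows that, in a local trivialization with fiber coordinate $t$, the ideal of $W_0$ is generated by a unique monic polynomial $t^d+\dots+a_0$. Here $d\ge1$, the coefficients are regular functions, and $a_0$ vanishes nowhere. The function $h=t^d/a_0$ does not depend on the trivialization. It is thus a nowhere vanishing regular function on $B$, and $h(\sigma(t)L)=t^dh(L)$.

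By Rosenlicht's theorem, $h$ is a multiple of a character of $B$. Let $B_0$ be the identity component of the kernel of this character. Then $B_0$ does not contain $\sigma(\CC^*)$, and $B=B_0\cdot\sigma(\CC^*)$. Hence $\pi(B_0)=A$, which contradicts Lemma \ref{lem:subgroup}.
\end{proof}

\section{Proofs of Theorems \ref{thm:unitary} and \ref{thm:complex}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:complex}}
By Proposition \ref{prop:analytic}, $Z_\lambda$ is a closed analytic subset of $\cH\cong\CC^{2G}$, and it is invariant under $\cL$. Suppose that it has dimension at least $2G-1$. It then contains a closed hypersurface of $\cH$, which is the zero set of an entire function $F$. Fix $\theta_*$ with $F(\theta_*)=0$, and let $\omega$ be given by Proposition \ref{prop:codim}.

\smallskip
\emph{The hypersurface reaches infinity in the direction of $\omega$.} Let $\Pi=\{s\omega+\bar s\bar\omega\mid s\in\CC\}$, a real plane in $H^1(X,\RR)$. We restrict $F$ to the complex plane $\theta_*+\Pi+i\Pi$. Suppose that the $\Pi$-components of its zeros were bounded. Then $1/F$ would be holomorphic on the tube over the exterior of a disc in $\Pi$. This exterior is connected, so $1/F$ would be entire on the plane by Bochner's theorem. This contradicts $F(\theta_*)=0$. Hence $F$ has zeros
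\[
\theta_*+s_j\omega+\bar s_j\bar\omega+i\rho_j,\qquad\rho_j\in\Pi,\quad\tau_j:=|s_j|\to\infty .
\]

The map $\alpha\mapsto\alpha-\bar\alpha$ is a real isomorphism $\Omega\to\cH_u$. We may therefore choose $\alpha_j\in\Omega$ with $\alpha_j-\bar\alpha_j\in\cL$ and $\alpha_j-s_j\omega$ bounded. We also choose $\ell_j\in\cL$ with $i\rho_j-\ell_j$ bounded. The entire functions
\[
F_j(\theta)=F(\theta+\alpha_j+\bar\alpha_j+\ell_j)
\]
then have zeros $\theta_j^0$ that form a bounded sequence. Along a subsequence, $\theta_j^0\to\theta^0$ and $\alpha_j/\tau_j\to c\,\omega$ with $|c|=1$.

Apply Proposition \ref{prop:limit} to the form $c\,\omega$, and pass to the subsequence it provides. Together with Proposition \ref{prop:codim}, it gives a closed analytic set $W'\subset\cH$ of codimension at least two such that
\begin{equation}\label{eq:limitpts}
\text{every limit point of zeros of the $F_j$ lies in }W'.
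\end{equation}

\smallskip
\emph{Hypersurfaces cannot converge to $W'$.} Choose $v\in\cH$ such that the line $\theta^0+\CC v$ is not contained in $W'$. There are then $r>0$ and a closed ball $\mathcal B$ around $\theta^0$ such that the compact set $\{\theta+zv\mid\theta\in\mathcal B,\ |z|=r\}$ misses $W'$. By \eqref{eq:limitpts}, $F_j$ has no zero on this set for large $j$.

By the argument principle, the number of zeros of $z\mapsto F_j(\theta+zv)$ in $\{|z|<r\}$ does not depend on $\theta\in\mathcal B$. It is positive for $\theta=\theta_j^0$, hence for every $\theta\in\mathcal B$. Applying \eqref{eq:limitpts} again, we get $\mathcal B\subset W'+\CC v$. But $W'+\CC v$ is a holomorphic image of a space of dimension at most $2G-1$, so it has measure zero. This contradiction proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:unitary}}
For unitary characters the eigenvalues are real and non-negative. Since $Z$ is closed and $[0,\Lambda]$ is compact, $\cU_\Lambda$ is open.

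By Theorem \ref{thm:complex}, the fibers of the function $\lambda$ on $Z$ have dimension at most $2G-2$. Hence $\dim Z\le2G-1$.

Let $\theta_0\in\cH_u$. By Proposition \ref{prop:analytic}, $Z$ has finitely many points in $\{\theta_0\}\times[0,\Lambda]$, and each is isolated in $Z\cap(\{\theta_0\}\times\CC)$. Near each of them, the projection $Z\to\cH$ is thus a finite map. Its image is an analytic germ of dimension at most $2G-1$, which lies in the zero set of a non-zero holomorphic germ at $\theta_0$. Let $f$ be the product of these germs. Since $Z$ is closed, $f$ vanishes at every $\theta\in\cH_u$ near $\theta_0$ with $\chi_\theta\notin\cU_\Lambda$. As $\cH=\cH_u\otimes_\RR\CC$, the restriction of $f$ to $\cH_u$ is not identically zero. This proves the second property.

For the third, choose a primitive vector $v\in\cL$ on which the lowest order homogeneous part of $f$ at $\theta_0$ does not vanish. By the Weierstrass preparation theorem, there is a bounded neighborhood of $\theta_0$ in which each line parallel to $v$ contains a bounded number of zeros of $f$. The points of $m^{-1}\cL$ in this neighborhood lie on $O(m^{2G-1})$ such lines. Finitely many such neighborhoods cover $\TT$, which gives the bound.

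Finally, each $\cU_\Lambda$ is open, dense and of full measure, and we intersect over $\Lambda\in\mathbb N$. \qed

\subsection{Proof of Corollary \ref{cor:lines}}
By Theorem \ref{thm:unitary} and Fubini's theorem in polar coordinates, for almost every $\theta\in\cH_u$ all the sets $\{t\in\RR\mid\chi_{t\theta}\notin\cU_\Lambda\}$ have measure zero. Fix such a $\theta$.

The set $\{(t,\lambda)\in\CC^2\mid(t\theta,\lambda)\in Z\}$ is analytic, with discrete fibers over $t$. Near one of its points $(t_0,\lambda_0)$ with $t_0$ real, its projection to the $t$-line is therefore either $\{t_0\}$ or a neighborhood of $t_0$. The second alternative would give cusp forms with bounded eigenvalue for all real $t$ near $t_0$, which we have excluded. Since only finitely many $\lambda_0\le\Lambda$ lie over each $t_0$, the corollary follows. \qed

\section{Proof of Theorem \ref{thm:tower}}\label{sec:towers}

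\subsection{Abelian covers}
\begin{prop}\label{prop:covers}
Let $\Gamma$ be a non-uniform lattice of genus $G\ge1$ and let $\Lambda>0$. There is a constant $C=C(\Gamma,\Lambda)$ with the following properties.
\begin{enumerate}
\item For every $m\ge1$, the kernel $\Gamma[m]$ of $\Gamma\to H_1(X,\ZZ/m)$ has index $m^{2G}$, and $N(\Gamma[m],\Lambda)\le Cm^{2G-1}$.
\item For every prime $\ell$, some normal subgroup $\Gamma''\subset\Gamma$ of index $\ell$ satisfies $N(\Gamma'',\Lambda)\le C$.
\end{enumerate}
\end{prop}

\begin{proof}
For a finite subgroup $\mathcal F\subset\TT$, let $\Gamma_{\mathcal F}$ be the common kernel of its elements. This is a normal subgroup of index $|\mathcal F|$, and it contains all parabolic elements of $\Gamma$. Decomposing its cusp forms under the abelian group $\Gamma/\Gamma_{\mathcal F}$ gives
\[
N(\Gamma_{\mathcal F},\Lambda)=\sum_{\chi\in\mathcal F}N(\Gamma,\chi,\Lambda).
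\]
By Theorem \ref{thm:unitary} and the uniform bound in Proposition \ref{prop:analytic},
\[
\sum_{\chi^m=1}N(\Gamma,\chi,\Lambda)\le C_0\,m^{2G-1}.
\]
This is (1). For $m=\ell$ prime, the non-trivial characters with $\chi^\ell=1$ are partitioned among $(\ell^{2G}-1)/(\ell-1)\ge\ell^{2G-1}$ subgroups of order $\ell$. For at least one of these subgroups $\mathcal F$, the non-trivial elements contribute at most $C_0$. Then $N(\Gamma_{\mathcal F},\Lambda)\le N(\Gamma,\Lambda)+C_0$, which gives (2).
\end{proof}

\subsection{Construction of the towers}
Let $\Gamma$ now be a non-uniform lattice of any genus, with set of cusps $P$. Let $\Gamma^{(n)}$ be the intersection of its subgroups of index at most $n$. Since $\Gamma$ is finitely generated and residually finite, the groups $\Gamma^{(n)}$ form a tower.

We check that $\Gamma^{(n)}$ has positive genus for large $n$. Fix an integer $b>2\pi|P|/\Area(\Gamma\backslash\HH)$. For large $n$, the normal subgroup $\Gamma^{(n)}$ is torsion-free and contains none of the first $b$ powers of the primitive parabolic elements of $\Gamma$. If $d$ is its index, it then has at most $d|P|/b$ cusps. By the Gauss--Bonnet formula, its genus $G_n$ satisfies
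\[
2G_n-2\ge d\Big(\frac{\Area(\Gamma\backslash\HH)}{2\pi}-\frac{|P|}b\Big)>0 .
\]

Put $\Gamma_0=\Gamma$, and suppose that $\Gamma_{n-1}$ has been constructed. Choose $k\ge n$ so large that $\Gamma'=\Gamma^{(k)}$ has positive genus and is contained in $\Gamma_{n-1}$. We apply Proposition \ref{prop:covers} to $\Gamma'$, with $\Lambda=n$.

For part (1), take $\Gamma_n=\Gamma'[m]$ with $m\ge n\,C(\Gamma',n)$. Conjugation by $\Gamma$ preserves $\Gamma'$ and permutes its regular characters of order dividing $m$. Hence $\Gamma_n$ is normal in $\Gamma$. Moreover,
\[
\frac{N(\Gamma_n,n)}{[\Gamma:\Gamma_n]}\le\frac{C(\Gamma',n)}m\le\frac1n .
\]
Since $\Gamma_n\subset\Gamma^{(n)}$, the sequence $(\Gamma_n)$ is a tower, and (1) follows.

For part (2), choose a prime $\ell$ so large that $f(\ell\,[\Gamma:\Gamma'])\ge C(\Gamma',n)$. Let $\Gamma_n$ be the subgroup of index $\ell$ in $\Gamma'$ given by Proposition \ref{prop:covers}(2). Then $\Gamma_n\subset\Gamma^{(n)}$ and $N(\Gamma_n,n)\le f([\Gamma:\Gamma_n])$. \qed

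\begin{thebibliography}{ABB+17}

\bibitem[ABB+17]{7s} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017).

\bibitem[ACGH85]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem[Ax72]{Ax} J.~Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972).

\bibitem[BV01]{BV} E.~Balslev and A.~Venkov, \emph{Spectral theory of Laplacians for Hecke groups with primitive character}, Acta Math. \textbf{186} (2001).

\bibitem[Buk08]{Bu} A.~Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008).

\bibitem[Chi89]{Ch} E.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

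\bibitem[CdV83]{CdV} Y.~Colin de Verdi\`ere, \emph{Pseudo-laplaciens II}, Ann. Inst. Fourier \textbf{33} (1983).

\bibitem[DW79]{DW} D.~DeGeorge and N.~Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, I and II, Ann. of Math. \textbf{107} (1978) and \textbf{109} (1979).

\bibitem[DH99]{DH} A.~Deitmar and W.~Hoffmann, \emph{On limit multiplicities for spaces of automorphic forms}, Canad. J. Math. \textbf{51} (1999).

\bibitem[Del86]{De} P.~Delorme, \emph{Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$}, Duke Math. J. \textbf{53} (1986).

\bibitem[FLM15]{FLM} T.~Finis, E.~Lapid and W.~M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem[GT11]{GT} C.~Guillarmou and L.~Tzou, \emph{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J. \textbf{158} (2011).

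\bibitem[HJ18]{HJ} L.~Hillairet and C.~Judge, \emph{Hyperbolic triangles without embedded eigenvalues}, Ann. of Math. \textbf{187} (2018), arXiv:1402.4533.

\bibitem[H\"or90]{Ho} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem[HT26]{HT} T.~Humbert and Z.~Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.

\bibitem[Kir09]{Ki} J.~Kirby, \emph{The theory of the exponential differential equations of semiabelian varieties}, Selecta Math. \textbf{15} (2009).

\bibitem[KT90]{KT} H.~Kn\"orrer and E.~Trubowitz, \emph{A directional compactification of the complex Bloch variety}, Comment. Math. Helv. \textbf{65} (1990).

\bibitem[LP76]{LP} P.~Lax and R.~Phillips, \emph{Scattering theory for automorphic functions}, Princeton University Press, 1976.

\bibitem[Luo01]{Lu} W.~Luo, \emph{Nonvanishing of $L$-values and the Weyl law}, Ann. of Math. \textbf{154} (2001).

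\bibitem[OS79]{OS} T.~Oda and C.~S.~Seshadri, \emph{Compactifications of the generalized Jacobian variety}, Trans. Amer. Math. Soc. \textbf{253} (1979).

\bibitem[PR13]{PR} Y.~Petridis and M.~Risager, \emph{Dissolving cusp forms: higher order Fermi's golden rules}, Mathematika \textbf{59} (2013), arXiv:1003.2820.

\bibitem[PS85]{PS85} R.~Phillips and P.~Sarnak, \emph{On cusp forms for co-finite subgroups of $\mathrm{PSL}(2,\RR)$}, Invent. Math. \textbf{80} (1985).

\bibitem[PS91]{PS91} R.~Phillips and P.~Sarnak, \emph{The spectrum of Fermat curves}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem[PS94]{PS94} R.~Phillips and P.~Sarnak, \emph{Cusp forms for character varieties}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem[Ros61]{Ro} M.~Rosenlicht, \emph{Toroidal algebraic groups}, Proc. Amer. Math. Soc. \textbf{12} (1961).

\bibitem[Sar90]{Sa90} P.~Sarnak, \emph{On cusp forms II}, in Festschrift in honor of I.~I.~Piatetski-Shapiro, Part II, Israel Math. Conf. Proc. \textbf{3} (1990).

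\bibitem[Sar03]{Sa03} P.~Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. \textbf{40} (2003).

\bibitem[Ser88]{Se} J.-P.~Serre, \emph{Algebraic groups and class fields}, Springer, 1988.

\bibitem[Tho73]{Th} L.~Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973).

\bibitem[Wol94]{Wo} S.~Wolpert, \emph{Disappearance of cusp forms in special families}, Ann. of Math. \textbf{139} (1994).

\end{thebibliography}
\end{document}
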